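# Skew-shift Schrödinger operators: spectral intervals at every coupling, and no gaps at large coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H=h\Delta+f(y+nx+n^2\alpha)$ on $\ell^2(\mathbb Z)$, where $f$ is any non-constant real-analytic function on the circle. For every $h>0$ and almost every $\alpha$, we prove that the spectrum contains an interval on which the Lyapunov exponent is positive and Anderson localization holds. For small $h$ and every $\alpha$ in an explicit class of full measure, we prove that the spectrum is a single interval. Both proofs use the fact that eigenvalue counts have bounded fluctuations in a spectral gap.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$, and let $f:\mathbb T\to\mathbb R$ be non-constant and real-analytic. For $h>0$, irrational $\alpha$ and $z=(x,y)\in\mathbb T^2$, put
$$(H(z)\psi)(n)=h\big(\psi(n+1)+\psi(n-1)\big)+f(\theta_n)\psi(n),\qquad \theta_n=y+nx+n^2\alpha .$$
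The coupling constant is $1/h$. The skew-shift $T(x,y)=(x+2\alpha,\,y+x+\alpha)$ is minimal and uniquely ergodic, and $\theta_n\circ T=\theta_{n+1}$. Hence the spectrum $\Sigma$ does not depend on $z$. The phase $z=0$ gives the potential $f(n^2\alpha)$. We write $L(E)$ for the Lyapunov exponent.

It is conjectured that at every coupling this operator behaves like a random one: $\Sigma$ has no gaps, $L>0$, and Anderson localization holds ([B05, Ch. 15], [K1]). All three statements fail for the weakly coupled almost Mathieu operator.

### Previous results

*Large coupling.* Herman's argument [H] gives $L>0$ for $f(t)=2\cos2\pi t$ and $h<1$. For analytic $f$ and small $h$, Bourgain, Goldstein and Schlag [BGS] proved $L>0$, and localization for most parameters.

Krüger [K1] proved that for Diophantine $\alpha$, given $\delta>0$ and $h$ small enough, $\Sigma$ contains $\{f(t):|f'(t)|\ge\delta\}$. This leaves out the spectral edges and some critical values of $f$. Goldstein, Schlag and Voda [GSV] proved that the spectrum is an interval for a different model, multi-frequency shifts with generic trigonometric polynomials at large coupling.

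*Small coupling.* For the cosine, Bourgain proved that $L>0$ for most energies when $\alpha$ is sufficiently small [B00]. He also found point spectrum whose closure has positive measure, for a set of $\alpha$ whose measure tends to zero with the coupling [B02]. Krüger [K3] treated a specially designed sampling function on $\mathbb T^2$. Han, Lemm and Schlag [HLS] gave a conditional finite-size criterion. Shi and Wen [SW] recently proved localization at all couplings for the unbounded potential $\tan\pi t$, using its algebraic structure.

To my knowledge, no interval in $\Sigma$ was known outside the large-coupling regime, and absence of gaps was not known at any coupling. For generic continuous sampling functions on $\mathbb T^2$ the spectrum is a Cantor set [ABD].

### New results

**Theorem 1 (every coupling).** *Let $h>0$ be arbitrary. For Lebesgue almost every $\alpha$ there is a non-empty open set $\mathcal G\subset\mathbb R$ such that:*

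1. *$\mathcal G\subset\Sigma$, and $L(E)>0$ for all $E\in\mathcal G$.*
2. *For almost every $z$, the spectrum of $H(z)$ in $\mathcal G$ is pure point, with exponentially decaying eigenfunctions.*

*At weak coupling these intervals occur throughout the band:*

3. *Take $h=1$ and replace $f$ by $\lambda f$. For each open interval $\mathcal I\subset(-2,2)$ there is $\lambda_0(f,\mathcal I)>0$ such that $\mathcal G\cap\mathcal I\ne\emptyset$ for each $0<\lambda<\lambda_0$ and almost every $\alpha$.*

The second theorem assumes that for some $c,\tau>0$,
$$\|q\alpha\|\ge \frac{c}{q\log^{\tau}(2q)}\qquad(q\ge1).\tag{DC}$$
This holds for almost every $\alpha$ and for every quadratic irrational.

**Theorem 2 (no gaps at large coupling).** *If $\alpha$ satisfies (DC), there is $h_0(f,\alpha)>0$ such that $\Sigma$ is a single interval for all $0<h<h_0$.*

No assumption is made on the critical points of $f$.

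The full conjecture remains open. We do not show that $\mathcal G$ is dense in $\Sigma$, and the null set of frequencies in Theorem 1 depends on $(f,h)$ and is not explicit. Condition (DC) is of the type used in [BGS] and is stronger than the one in [K1].

### Method

We correlate the eigenvalue count and the logarithm of the determinant with a quadratic Weyl sum. This gives two functions $A(E)$ and $B(E)$. The first vanishes off $\Sigma$, the second vanishes almost everywhere on $\{L=0\}$, and a sum rule shows that $\int EAB\,dE>0$ (Section 3). Near a typical energy with $L>0$, the function $A$ is continuous, which produces an interval (Sections 4 and 5).

For Theorem 2, a gap gives a solution $g$ of a cohomological equation with $\int e(g)=0$. We show that $g$ must tend to zero as $h\to0$ (Section 6).

The Fourier analysis of this cohomological equation goes back to Katok [Ka]; see also [AFU]. Section 4 is a variant of the multiscale method of [BGS], and starting such a scheme at Lebesgue-typical energies is an idea found in [CGS, K2]. Section 7 follows [BG, BGS].

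## 2. Preliminaries

Fix $\bar h$, assume $0<h\le\bar h$, and put $R=\|f\|_\infty+2\bar h+1$. We write $\langle F\rangle=\int_{\mathbb T^2}F\,dz$, and $|S|$ for Lebesgue measure.

For an integer interval $I$, let $H_I$ be the restriction of $H$ to $I$, and put
$$P_I=\det(H_I-E),\qquad G_I=(H_I-E)^{-1},\qquad N_I(E)=\#\{\text{eigenvalues of }H_I\text{ below }E\}.$$
A subscript $k$ stands for $I=[0,k)$. Removing one bond is a perturbation with one positive and one negative eigenvalue. So for adjacent intervals,
$$|N_{I\cup I'}-N_I-N_{I'}|\le1,\qquad\text{and hence}\qquad |\langle N_k\rangle-k\rho|\le1,\tag{2.1}$$
where $\rho=\lim\langle N_k\rangle/k$ is the integrated density of states.

We use the standard facts [DF] that $\rho$ is continuous, that $\operatorname{supp}d\rho=\Sigma$, and that
$$L(\zeta)=\Lambda(\zeta)-\log h,\qquad \Lambda(\zeta)=\int\log|\zeta-t|\,d\rho(t).$$

The next lemma is a form of gap labelling [J].

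**Lemma 2.1.** *If $E\notin\Sigma$, then $\sup_{k,z}|N_k(E;z)-k\rho(E)|<\infty$.*

*Proof.* Identify $\mathbb{RP}^1$ with $\mathbb R/\mathbb Z$. The projective action of the one-step transfer matrix has a lift $F_z:\mathbb R\to\mathbb R$ that depends continuously on $f(y)$, hence on $z\in\mathbb T^2$. By Sturm oscillation theory, the orientation and lift can be chosen so that, uniformly,
$$F_{T^{k-1}z}\circ\dots\circ F_z(t)-t=N_k(E;z)+O(1).$$

By Johnson's theorem [J] the cocycle is uniformly hyperbolic, so it has a continuous invariant line field. Lift this to a function $s(x,y)=jx+j'y+(\text{periodic})$ on $\mathbb R^2$. The function $F_z(s(z))-s(Tz)$ is continuous and integer-valued on $\mathbb R^2$, so it is a constant $m$. Replacing $x$ by $x+1$ changes it by $-j'$, so $j'=0$. Therefore
$$N_k=km+s(T^kz)-s(z)+O(1)=k(m+2j\alpha)+O(1).\qquad\square$$

**Lemma 2.2.** *Assume (DC). The following bounds are uniform in $z$.*

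*(a) If $l\ne0$ and $I$ is an interval of at most $k$ integers, then*
$$\Big|\sum_{i\in I}e(l\theta_i)\Big|\le C(|l|k)^{1/2}\log^C(2|l|k).$$

*(b) If $S=\{Q>0\}$ for a real trigonometric polynomial $Q$ of degree at most $d$, then*
$$\big|\#\{0\le i<k:T^iz\in S\}-k|S|\big|\le Cd^2k^{11/12}.$$
*The same holds, with $d^C$ in place of $d^2$, for semi-algebraic $S\subset[0,1]^2$ of degree $d$.*

*Proof.* (a) Weyl differencing bounds the square of the sum by $Ck+C\sum_{s=1}^k\|2ls\alpha\|^{-1}$. The points $2ls\alpha$, $0\le s\le k$, are $\delta$-separated with $\delta^{-1}\le C|l|k\log^\tau(2|l|k)$. So the last sum is at most $C\delta^{-1}\log 2k$.

(b) Apply the Erdős–Turán–Koksma inequality with cutoff $k^{1/3}$, using (a) for characters involving $y$ and (DC) for the others. The orbit segment has discrepancy $O(k^{-1/4})$ for rectangles. Now use a generic $K\times K$ grid with $K\approx k^{1/12}$. The set $\{Q=0\}$ has $O(d^2)$ components and meets each grid line in $O(d)$ points, so it meets $O(d^2K)$ cells. The total error is $O(K^2k^{3/4}+d^2k/K)$. The semi-algebraic case is the same. $\square$

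## 3. A sum rule

Choose $\varphi(t)=\cos2\pi(lt+t_0)$ with $l\ge1$ and $b:=\int f\varphi\ne0$. Put $\varphi_i=\varphi(\theta_i)$ and $S_I=\sum_{i\in I}\varphi_i$. The $\theta_i$ are uniformly distributed and pairwise independent on $\mathbb T^2$. Hence
$$\langle S_n^2\rangle=n/2,\qquad \langle S_n\operatorname{tr}H_n\rangle=nb.$$
Define
$$A_n(E)=\tfrac1n\langle N_n(E)\,S_n\rangle,\qquad B_n(E)=\tfrac1n\langle \log|P_n(E)|\,S_n\rangle .$$
Since $\langle S_n\rangle=0$, the function $A_n$ is supported in $[-R,R]$. Since $\int_{-R}^RN_n\,dE=nR-\operatorname{tr}H_n$, we have $\int A_n=-b$.

Let $\mathcal Ha(E)=\text{p.v.}\int a(t)(E-t)^{-1}dt$. This operator is bounded and antisymmetric on $L^2(\mathbb R)$. For compactly supported $a$ of bounded variation, $\int\log|E-t|\,da(t)=\mathcal Ha(E)$ almost everywhere. In particular $B_n=\mathcal HA_n$.

**Proposition 3.1.** *For almost every $\alpha$, the functions $A_n$ and $B_n$ converge along $n=2^s$, in $L^2(\mathbb R)$ and almost everywhere, to $A$ and $B=\mathcal HA$. Moreover:*

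*(a) $\int E\,A(E)B(E)\,dE=b^2/2$.*

*(b) $A=0$ almost everywhere outside $\Sigma$.*

*(c) $B=0$ almost everywhere on $Z=\{E\in\mathbb R:L(E)=0\}$.*

Convergence comes from averaging over $\alpha$. Below, $\|\cdot\|$ is the $L^2$ norm in all variables present, with $(\alpha,x,y)\in\mathbb T^3$ and $E\in[-R,R]$.

**Lemma 3.2.** *Let $F(\alpha,x,y,E)$ be real and square integrable. Suppose that translation by any $\delta$, in $\alpha$ or in $x$, changes $F$ by at most $(\Theta|\delta|)^{1/2}$ in norm. If $I\subset\{d:d_0\le|d|\le2n\}$ with $d_0\ge1$, then*
$$\Big\|\sum_{d\in I}\langle F\varphi_d\rangle\Big\|\le C(\Theta/d_0)^{1/2}\log2n .$$

*Proof.* Expand $F=\sum\hat F(k,j,l';E)\,e(k\alpha+jx+l'y)$. Averaging the hypothesis over $\delta\in[0,1/K]$ shows that the part of $F$ with $|k|\ge K$ has squared norm at most $C\Theta/K$. The same holds for the part with $|j|\ge K$. It suffices to bound
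$$\sum_{d\in I}\langle F\,e(-l\theta_d)\rangle=\sum_{d\in I}\sum_k\hat F(k,ld,l;E)\,e\big((k-ld^2)\alpha\big).$$

Split this sum according to the size of $k$. By Cauchy–Schwarz and Parseval, the squared norm of a piece is at most the total squared norm of its coefficients times its multiplicity. Here the multiplicity is the largest number of terms sharing one frequency $k-ld^2$. Distinct values of $d^2$, $d\in I$, are at least $d_0$ apart. This gives the following bounds, up to constants.

| Range | Multiplicity | Squared norm of coefficients |
|---|---|---|
| $\lvert k\rvert<d_0$ | $1$ | $\Theta/d_0$, since $\lvert ld\rvert\ge d_0$ |
| $K\le\lvert k\rvert<2K$, with $K\ge d_0$ | $K/d_0$ | $\Theta/K$ |
| $\lvert k\rvert\ge n^2$ | $n$ | $\Theta/n^2$ |

We need $O(\log 2n)$ pieces, and each has squared norm at most $C\Theta/d_0$. $\square$

*Proof of Proposition 3.1.* **Convergence.** Put $r_1=N_1$, and $r_m=N_{[0,m)}-N_{[0,m/2)}-N_{[m/2,m)}$ for $m=2,4,8,\dots$. Then $|r_m|\le1$, and for dyadic $n$,
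$$N_n=\sum_{m\le n\text{ dyadic}}\ \sum_{a\in m\mathbb Z\cap[0,n)}r_m\circ T^a.\tag{3.1}$$
For any two potentials $V,V'$, changing one site at a time gives
$$\int|N_I(E;V)-N_I(E;V')|\,dE\le\sum_{i\in I}|V_i-V_i'|.$$
Since $f$ is Lipschitz and $|r_m|\le1$, Lemma 3.2 applies to $r_m$ with $\Theta=Cm^3$.

By $T$-invariance of Lebesgue measure,
$$2n(A_{2n}-A_n)=\langle r_{2n}S_{2n}\rangle+\langle N_{[0,n)}S_{[n,2n)}\rangle+\langle N_{[n,2n)}S_{[0,n)}\rangle.$$
The first term is $O(\sqrt n)$. Insert (3.1) in the other two, and use $\langle (r_m\circ T^a)\varphi_i\rangle=\langle r_m\varphi_{i-a}\rangle$.

Fix $m$. By Cauchy–Schwarz each block contributes $O(\sqrt n)$, for a total of $O(n^{3/2}/m)$. Alternatively, use this bound only for the block adjacent to the site $n$, and use Lemma 3.2 with $d_0=m,2m,\dots$ for the others. The total is then at most
$$C\sqrt n+C\sum_{j=1}^{n/m}\Big(\frac{m^3}{jm}\Big)^{1/2}\log2n\le C\sqrt{mn}\,\log 2n .$$
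Using the first bound for $m\ge n^{2/3}$ and the second otherwise, we obtain
$$\|A_{2n}-A_n\|_{L^2(d\alpha\,dE)}\le Cn^{-1/6}\log2n.$$
Thus $\sum_s\|A_{2^{s+1}}-A_{2^s}\|_{L^2(dE)}<\infty$ for almost every $\alpha$. Since $\mathcal H$ is bounded, the same holds for $B_n$.

**(a)** We have $E\,\mathcal HA(E)-\mathcal H(tA)(E)=\int A=-b$. Multiply by $A(E)$ and integrate. Antisymmetry of $\mathcal H$ gives $2\int EAB=b^2$.

**(b)** For $E\notin\Sigma$, Lemma 2.1 gives $A_n(E)=\frac1n\langle(N_n-n\rho)S_n\rangle=O(n^{-1/2})$.

**(c)** Put $u_n=\log|h^{-n}P_n|=-\log|hG_n(0,n-1)|$. The function $G_n(0,n-1)$ of $E$ is the Cauchy transform of a measure of total variation at most $1$. The weak $(1,1)$ inequality gives $|\{E:u_n<-s\}|\le Ce^{-s}$ for each $z$. Hence
$$\int\big\langle u_n^-+(u_n^-)^2\big\rangle\,dE\le C.$$

By (2.1), $\langle u_n\rangle-nL=\mathcal H(\langle N_n\rangle-n\rho)$ is bounded in $L^2(\mathbb R)$. As $Z\subset[-R,R]$, it follows that $\langle u_n^+\rangle$ is bounded in $L^1(Z)$. By unique ergodicity and Furman's uniform upper bound [F], $\varepsilon_n(E):=n^{-1}\sup_zu_n^+\to0$ for each $E\in Z$. Finally,
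$$B_n^2\le\frac{\langle u_n^2\rangle}{n}\le\varepsilon_n\langle u_n^+\rangle+\frac{\langle(u_n^-)^2\rangle}{n},$$
which tends to zero in measure on $Z$. $\square$

This section did not use analyticity. It shows that $\Sigma\cap\{L>0\}$ has positive measure for every non-constant Lipschitz $f$, every $h>0$ and almost every $\alpha$.

## 4. A finite-size criterion

In this section $\alpha$ satisfies (DC) and $|E|\le R$. Constants may depend on $f,\alpha,\bar h$, but **not on $h\le\bar h$ or on $E$**. Put $\kappa=1/200$ and $\sigma=\kappa/4$.

**Lemma 4.1.** *For large $M$, all $0\le k\le M$, all $z$, and $\exp(-M^\kappa)\le\eta\le1$,*
$$\big|\log|P_k(E+i\eta;z)|-k\Lambda(E+i\eta)\big|\le M^{1-\kappa}.$$

*Proof.* Put $t=M^\kappa$, $m=\lceil t^3\rceil$ and $\Phi_k=\log|P_k(E+i\eta)|$. Then $|\Phi_k|\le Ckt$. The function $s\mapsto\log|s-E-i\eta|$ has variation $O(t)$ on $[-R,R]$, so (2.1) gives
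$$|\Phi_{k+k'}-\Phi_k-\Phi_{k'}\circ T^k|\le Ct,\qquad|\langle\Phi_m\rangle-m\Lambda(E+i\eta)|\le Ct .$$
Cut $[0,k)$ into blocks of length $m$ and average over the $m$ offsets:
$$\Phi_k=\frac1m\sum_{i=0}^{k-1}\Phi_m\circ T^i+O(Mt/m+mt).$$

Truncate the Fourier series of $f$ at degree $Ct$, with uniform error at most $e^{-2t}$. This changes $\Phi_m$ by at most $1$. It makes $e^{2\Phi_m}$ a trigonometric polynomial of degree $O(tm^2)=O(t^7)$. Apply Lemma 2.2(b) to the superlevel sets of the modified $\Phi_m$, and integrate over its range, which has length $O(mt)$. The total error is $O(Mt^{-2}+t^4+t^{15}M^{11/12})=o(M^{1-\kappa})$. $\square$

Let $\mu$ denote either Lebesgue measure on $\mathbb T^2$ or the larger set function
$$\mu_{\rm fib}(S)=\sup_x|\{y:(x,y)\in S\}|.$$
Both are subadditive and $T$-invariant. Consider the Wegner-type estimate
$$W(n):\qquad\mu\{z:\operatorname{dist}(E,\operatorname{spec}H_k(z))\le e^{-n}\}\le k\exp(-n^\sigma)\quad\text{for all }k\ge1 .$$

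We use Cartan's estimate [Le, Lecture 11] in the following form. Let $F$ be 1-periodic and holomorphic, with $\log|F|\le1$ on $|\operatorname{Im}t|\le10r$. Suppose every real interval of length $r$ contains a point where $\log|F|\ge-X$, with $X\ge1$. Then
$$|\{t\in\mathbb T:\log|F(t)|<-sX\}|\le Ce^{-cs},$$
with absolute constants.

**Lemma 4.2.** *Let $\gamma>0$, let $n$ be large in terms of $\gamma$, and put $M=n^{400}$. Suppose that $L(E+ie^{-2n})\ge\gamma$ and*
$$\mu\{\operatorname{dist}(E,\operatorname{spec}H_k)\le e^{-n}\}\le M^{-10}\qquad(1\le k\le M).$$
*Then for each $k\le M$, outside a set with $\mu\le\exp(-M^\sigma)$,*
$$|G_k(i,j)|\le\exp\big(-\gamma|i-j|+2M^{1-\kappa/3}\big)\quad\text{for all }i,j.\tag{4.1}$$
*Moreover $W(M)$ holds.*

*Proof.* Put $\eta=e^{-2n}$ and $\Lambda=\Lambda(E+i\eta)\ge-2n$. For $k\le M$ let
$$u=\log|P_k(E;z)|-k\Lambda-M^{1-\kappa}.$$
Since $|P_k(E)|\le|P_k(E+i\eta)|$, Lemma 4.1 gives $u\le0$ on $\mathbb T^2$. Where $\operatorname{dist}(E,\operatorname{spec}H_k)>e^{-n}$, the logarithms of these two moduli differ by at most $ke^{-2n}$. So $u\ge-3M^{1-\kappa}$ outside a set with $\mu\le M^{-10}$.

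Complexify one of $x,y$ to a strip of width $c/M$, keeping the other real. There $u\le CnM$. By the three-lines theorem, $u\le1$ on the strip of width $10M^{-3}$. So Cartan's estimate is available in either variable with $r=M^{-3}$. Put $\varepsilon=C\exp(-cM^{\kappa/3})$.

If $\mu=\mu_{\rm fib}$, Cartan's estimate in $y$ gives $\mu\{u<-M^{1-2\kappa/3}\}\le\varepsilon$.

If $\mu$ is Lebesgue measure, the same fibrewise bound holds for all $x$ outside a set of measure $M^{-5}$. Then, for $y$ outside a set of measure $\sqrt\varepsilon$, the $x$-section of $\{u<-M^{1-2\kappa/3}\}$ has measure at most $M^{-5}+\sqrt\varepsilon<r$. For these $y$, apply Cartan's estimate in $x$.

In both cases we obtain
$$\mu\{u<-M^{1-\kappa/3}\}\le\varepsilon+\sqrt\varepsilon\le\exp(-M^\sigma).$$
For $i\le j$, Cramer's rule reads $|G_k(i,j)|=h^{j-i}|P_{[0,i)}P_{(j,k)}/P_k|$. Insert the upper bounds in the numerator and the lower bound in the denominator. Since $\Lambda-\log h\ge\gamma$ and $-\Lambda\le2n$, this gives (4.1).

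For $k\le M$, (4.1) gives $\|G_k\|<e^M$, as $W(M)$ requires. Let $k>M$. Outside a set with $\mu\le k\exp(-M^\sigma)$, (4.1) holds on all subintervals of $[0,k)$ of length $M$. For such $z$, suppose that $H_k\psi=E'\psi$ with $|E'-E|\le e^{-M}$ and $\max|\psi|=|\psi(i)|=1$. Choose a subinterval of length $M$ containing $i$, each of whose ends is either an end of $[0,k)$ or at distance at least $M/3$ from $i$. Applying its Green function to the eigenvalue equation gives
$$1\le\big(Me^{-M}+2\bar he^{-\gamma M/3}\big)\exp(2M^{1-\kappa/3}),$$
which is false for large $n$. $\square$

We say that $E$ **satisfies the $(\gamma,n)$-criterion** if $n\ge n_*(\gamma)$, $W(n)$ holds, and $L(E+ie^{-2n})\ge2\gamma$. Here $n_*(\gamma)$ is large enough for the next proof.

Put $\chi_k=N_{[0,k)}(E)-N_{[1,k)}(E)$. By interlacing, $\chi_k$ takes values in $\{0,1\}$.

**Proposition 4.3.** *Suppose $E$ satisfies the $(\gamma,n)$-criterion. Then $L(E)\ge\gamma$. The following hold with an absolute $\beta\in(0,1)$, and with $C$ depending also on $\gamma$ and $n$.*

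*(a) $\mu\{\operatorname{dist}(E,\operatorname{spec}H_k)\le e^{-t}\}\le Ck\exp(-t^\beta)$ for all $k\ge1$ and $t\ge0$.*

*(b) For $k\ge C$, outside a set of measure $\exp(-k^\sigma)$,*
$$|G_k(i,j)|\le\exp(-\gamma|i-j|+4k^{1-\kappa/3})\quad\text{for all }i,j.$$

*(c) There is $\chi:\mathbb T^2\to\{0,1\}$ with $\|\chi-\chi_k\|_1\le C\exp(-k^\beta)$ and*
$$\Big\|N_k(E)-\sum_{i=0}^{k-1}\chi\circ T^i\Big\|_2\le C .$$

*(d) There are real trigonometric polynomials $Q_k$ of degree at most $Ck^3$ with $\|\chi-\mathbf 1_{\{Q_k<0\}}\|_1\le C\exp(-k^\beta)$. At every zero of $Q_k$, the energy $E$ is within $e^{-k}$ of $\operatorname{spec}H_{[0,k)}\cup\operatorname{spec}H_{[1,k)}$.*

*Proof.* Let $M=n^{400}$. The estimate $W(n)$ implies the measure hypothesis of Lemma 4.2, so $W(M)$ holds. By $W(n)$ and (2.1), with $k\approx\exp(n^\sigma/2)$,
$$\rho(E+e^{-n})-\rho(E-e^{-n})\le k\exp(-n^\sigma)+2/k\le C\exp(-n^\sigma/2).$$
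Splitting the integral defining $\Lambda$ at $|t-E|=e^{-n}$ gives
$$L(E+ie^{-2n})-L(E+ie^{-2M})\le e^{-2n}+CM\exp(-n^\sigma/2)\le1/n .$$
We can therefore iterate along $n_0=n$, $n_{s+1}=n_s^{400}$, losing at most $\sum1/n_s\le\gamma$ in the Lyapunov exponent. Thus $W(n_s)$ holds for every $s$, and $L(E)\ge\gamma$ by monotone convergence. Monotonicity in $t$ gives (a) with $\beta=\sigma/400$. We allow $\beta$ to decrease below.

For (b), apply Lemma 4.2 at a scale $M\in[k,2k]$. Its hypotheses follow from (a) and from $L(E+i\eta)\ge L(E)$.

For (c), put $m_k=G_k(0,0)=P_{[1,k)}/P_{[0,k)}$. When both determinants are non-zero, $m_k$ has sign $(-1)^{\chi_k}$. Schur complements give
$$m_k^{-1}=f(\theta_0)-E-h^2G_{[1,k)}(1,1),\qquad m_{k+1}-m_k=h^2G_k(0,k-1)^2G_{k+1}(k,k).$$
Use (b), and (a) with $t=\sqrt k$. For large $k$, outside a set of measure $C\exp(-k^\beta)$, we get $|m_k|\ge ce^{-\sqrt k}>|m_{k+1}-m_k|$, and so $\chi_{k+1}=\chi_k$. This proves the first claim. The second follows from $N_k=\sum_{i=0}^{k-1}\chi_{k-i}\circ T^i$ and $\sum_k\|\chi_k-\chi\|_2\le C$.

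For (d), truncate $f$ at degree $Ck$ with uniform error at most $e^{-k}$. Let $Q_k$ be $P_{[0,k)}P_{[1,k)}$ for the truncated potential. If $E$ is farther than $e^{-k}$ from both original spectra, then $Q_k$ is non-zero with sign $(-1)^{\chi_k}$. Now use (a) and (c). $\square$

## 5. Intervals at every coupling

Fix $h$, and let $\alpha$ satisfy (DC) and the conclusions of Proposition 3.1. Let $\mu$ be Lebesgue measure. Define $\mathcal G$ to be the union of all open intervals in $\Sigma$ on which a $(\gamma,n)$-criterion holds, for some $n$ and some rational $\gamma>0$. By Proposition 4.3, $L>0$ on $\mathcal G$.

**Proposition 5.1.** *Almost every $E_0$ with $A(E_0)\ne0$ and $L(E_0)>0$ belongs to $\mathcal G$.*

*Proof.* **The criterion holds near $E_0$.** Since $H_k$ has $k$ eigenvalues,
$$\int\big|\{z:\operatorname{dist}(E,\operatorname{spec}H_k)\le2e^{-n}\}\big|\,dE\le4ke^{-n}.$$
The integrand can exceed $k\exp(-n^\sigma)$ only if $k\le\exp(n^\sigma)$. The set of $E$ for which this happens for some $k$ therefore has measure at most $4\exp(2n^\sigma-n)$. By Borel–Cantelli, for almost every $E_0$ and all large $n$, the estimate $W(n)$ holds whenever $|E-E_0|\le e^{-n}$.

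Choose a rational $0<\gamma<L(E_0)/2$ and fix such an $n\ge n_*(\gamma)$. The function $L(E+ie^{-2n})$ is continuous in $E$ and exceeds $2\gamma$ at $E_0$. So the $(\gamma,n)$-criterion holds on an open interval $\mathcal I\ni E_0$.

**The functions $A_k$ converge uniformly on $\mathcal I$ to a continuous function.** By Proposition 4.3(c), uniformly on $\mathcal I$,
$$A_k(E)=\sum_{|i|<k}\Big(1-\frac{|i|}k\Big)\langle\chi\varphi_i\rangle+O(k^{-1/2}).\tag{5.1}$$
The map $E\mapsto\chi_k\in L^1(\mathbb T^2)$ is continuous, since by Proposition 4.3(a) a given $E\in\mathcal I$ is almost never a finite-volume eigenvalue. By uniform convergence, $E\mapsto\chi$ is continuous too. So each $\langle\chi\varphi_i\rangle$ is continuous in $E$.

Let $I$ be an integer interval in $\pm[J,2J]$, with $J$ large. By Proposition 4.3(d), $\chi$ is within $J^{-10}$ in $L^1$ of the indicator of a set whose horizontal sections consist of at most $\log^CJ$ arcs. For each arc, integration in $x$, partial summation and Lemma 2.2(a) give
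$$\Big|\sum_{i\in I}\int_{x_1}^{x_2}e(l\theta_i)\,dx\Big|\le C\sup_z\Big|\sum_{i\in I}\frac{e(l\theta_i)}{i}\Big|\le CJ^{-1/2}\log^CJ .$$
Hence $|\sum_{i\in I}\langle\chi\varphi_i\rangle|\le CJ^{-1/4}$, and $\sum_{i\in\mathbb Z}\langle\chi\varphi_i\rangle$ converges uniformly on $\mathcal I$. By (5.1), $A_k$ converges uniformly to its continuous sum $A^*$.

**Conclusion.** Discarding a null set of $E_0$, we have $A^*(E_0)=A(E_0)\neq0$. So $A^*\ne0$ near $E_0$. But $A_k(E)\to0$ for every $E\notin\Sigma$, by Lemma 2.1. Thus a neighbourhood of $E_0$ lies in $\Sigma$. $\square$

**Proof of Theorem 1(1).** By Propositions 3.1(c) and 5.1, $AB=0$ almost everywhere outside $\mathcal G$. Therefore
$$\int_{\mathcal G}E\,A(E)B(E)\,dE=\frac{b^2}2>0,$$
and $\mathcal G\ne\emptyset$. $\square$

**Proof of Theorem 1(3).** Subtracting the mean of $f$ shifts energies by $O(\lambda)$. So, after shrinking $\mathcal I$, we may assume $\int f=0$. Keep the same $\varphi$ and $b=\int f\varphi$ for all $\lambda$. For $\eta=\operatorname{Im}\zeta>0$, put
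$$D(\zeta)=\int\frac{A(t)}{\zeta-t}\,dt=\lim_{n=2^s\to\infty}\tfrac1n\langle S_n\operatorname{tr}\log(\zeta-H_n)\rangle,\qquad w(\zeta)=\int\log(\zeta-t)\,d\rho(t).$$
Let $w_0$ be $w$ for $\lambda=0$. We claim that, uniformly in $\alpha$ and $0<\eta\le2$,
$$\frac D\lambda=-\frac b{\sqrt{\zeta^2-4}}+O(\lambda\eta^{-3}),\qquad\frac{w-w_0}{\lambda^2}=\frac{\int f^2}{2(4-\zeta^2)}+O(\lambda\eta^{-3}).\tag{5.2}$$

The second formula is the second-order Taylor expansion of $n^{-1}\langle\operatorname{tr}\log(\zeta-H_n)\rangle$ in $\lambda$, using $\langle f(\theta_i)f(\theta_j)\rangle=\delta_{ij}\int f^2$.

For the first, let $\Gamma_s$ be $(\zeta-H_n)^{-1}$ at coupling $s\in[0,\lambda]$. Then
$$\partial_s\operatorname{tr}\log(\zeta-H_n)=-\sum_jf(\theta_j)\Gamma_s(j,j).$$
Replacing $\Gamma_s$ by $\Gamma_0$ gives the main term. The errors $F_j=[f(\theta_j)(\Gamma_s-\Gamma_0)(j,j)]\circ T^{-j}$ satisfy $|F_j|\le C\lambda\eta^{-2}$ and
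$$|\partial_xF_j|\le C\lambda\sup_z\sum_i|i-j|\,|\Gamma_s(i,j)|^2\le C\lambda\eta^{-3}.$$
The last step holds because the commutator of $\Gamma_s$ with the position operator has norm at most $2\eta^{-2}$. Since $\varphi_d$ has $x$-frequencies $\pm ld$, Cauchy–Schwarz gives $\sum_d|\langle F_j\varphi_d\rangle|\le C\lambda\eta^{-3}$. This proves (5.2).

Suppose now that $\mathcal G\cap\mathcal I=\emptyset$ along a sequence $\lambda\to0$, with frequencies $\alpha=\alpha(\lambda)$ as in this section. Then $AB=0$ almost everywhere on $\mathcal I$. The function $D$ is in the Hardy space $H^2$ of the upper half-plane, with boundary values $B-i\pi A$. So $D^2\in H^1$ has real boundary values on $\mathcal I$, and it extends across $\mathcal I$ by reflection.

Holomorphic functions on a disc $|\zeta-a|<r_0$, $a\in\mathbb R$, that are bounded by $C|\operatorname{Im}\zeta|^{-p}$ form a normal family. To see this, multiply by $((\zeta-a)^2-r^2)^p$ with $r<r_0$ and use the maximum principle.

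By (5.2), therefore, $D^2/\lambda^2\to b^2/(\zeta^2-4)$ locally uniformly on the disc with diameter $\mathcal I$. For small $\lambda$ it follows that $B^2-\pi^2A^2<0$, and so $A\ne0$, almost everywhere on the middle half $\mathcal I'$ of $\mathcal I$. By Proposition 5.1, $L=0$ almost everywhere on $\mathcal I'$.

The function $\operatorname{Re}(w-w_0)$ is the Poisson integral of its boundary values, which vanish on $\mathcal I'$. So $(w-w_0)/\lambda^2$ extends across $\mathcal I'$ with purely imaginary values there. These extensions again form a normal family. By (5.2) their limit is real and positive on $\mathcal I'$, a contradiction. $\square$

## 6. No gaps at large coupling

Assume (DC), and take $\bar h=1$ and $\mu=\mu_{\rm fib}$.

Since $f$ is analytic and non-constant, $|\{t:|f(t)-E|\le\varepsilon\}|\le C\varepsilon^c$ uniformly in $E$. Also $\operatorname{spec}H_k$ lies within $2h$ of $\{f(\theta_i):0\le i<k\}$. Hence, for a fixed large $n$, the estimate $W(n)$ holds for all $E$ once $h\le e^{-n}$. Moreover $L(E+ie^{-2n})\ge-2n-\log h$.

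So there is $h_1>0$ such that the $(1,n)$-criterion holds for all $h\le h_1$ and all $|E|\le R$. Proposition 4.3 applies with constants independent of $h$ and $E$.

### An estimate for the cohomological equation

Fix a smooth even function $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\mathcal P_1$ be the Fourier multiplier $\phi(j)$ on $\mathbb T$. For $J=2,4,\dots$, let $\mathcal P_J$ be the multiplier $\phi(j/J)-\phi(2j/J)$. These operators are uniformly bounded on $L^1$, and for $J\ge2$,
$$\|\mathcal P_Ju\|_1\le CJ^{-1}\operatorname{Var}u,\qquad\|\mathcal P_Ju\|_1\le CJ^{-1}\|\mathcal P_Ju'\|_1.\tag{6.1}$$
For $F$ on $\mathbb T^2$, put $F_{J,K}=\mathcal P_J^x\mathcal P_K^yF$ and
$$\|F\|_*=\sum_{J,K\text{ dyadic}}\Big(1+\frac JK\Big)\log^{\tau+2}(2JK)\,\|F_{J,K}\|_1 .$$

**Lemma 6.1.** *If $g\in L^2(\mathbb T^2)$ and $\langle g\rangle=0$, then $\|g\|_1\le C\|g\circ T-g\|_*$.*

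*Proof.* Put $Ug=g\circ T$ and $F=Ug-g$, and assume $\|F\|_*<\infty$. The operator $U$ sends $e(jx+ly)$ to a unimodular multiple of $e((j+l)x+ly)$. For $l\neq0$ it therefore increases the slope $j/l$ by one.

Let $\Pi_+$, $\Pi_-$ and $\Pi_0$ be the Fourier projections onto $\{l\ne0,\ j/l\ge0\}$, $\{l\ne0,\ j/l<0\}$ and $\{l=0\}$. Then $\Pi_+U^{-n}g\to0$ and $\Pi_-U^ng\to0$ in $L^2$. Telescoping gives
$$\Pi_+g=\sum_{i\ge1}\Pi_+U^{-i}F,\qquad\Pi_-g=-\sum_{i\ge0}\Pi_-U^iF.$$
Also
$$\Pi_0g=\sum_{j\ne0}\frac{\hat F(j,0)}{e(2j\alpha)-1}\,e(jx).$$
Insert $F=\sum F_{J,K}$ in these formulas. The rearrangement is valid for each Fourier coefficient, because $\|F\|_*<\infty$ implies $\sum_{J,K}\sum_j|\hat F_{J,K}(j,l)|<\infty$ for each $l$.

The slopes in $F_{J,K}$ have modulus at most $4J/K$, so only $i\le4J/K$ contribute to the first two sums. For these $i$, the polynomial $U^{\pm i}F_{J,K}$ has degree at most $10J$ in $x$ and $2K$ in $y$. On such polynomials, $\Pi_\pm$ is a sum of two rectangular partial sum operators, of $L^1$ norm $O(\log2J\log2K)$. So these terms contribute at most $C(1+J/K)\log^2(2JK)\|F_{J,K}\|_1$.

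Only $K=1$ contributes to $\Pi_0g$. The relevant convolution kernel has $L^1$ norm at most its $L^2$ norm. By the separation of the points $2j\alpha$, this is at most
$$C\Big(\sum_{0<|j|\le2J}\|2j\alpha\|^{-2}\Big)^{1/2}\le CJ\log^\tau 2J.$$
Summing over $J,K$ proves the lemma. $\square$

### Compactness of the functions $\chi$

**Lemma 6.2.** *The terms of the series $\|\chi\|_*$ have a summable majorant independent of $h\le h_1$ and $|E|\le R$.*

*Proof.* Put $X=\max(J,K)$ and $\delta(J)=\exp(-(\log J)^{\beta/2})$. We prove
$$\|\chi_{J,K}\|_1\le\frac{C\log^C2X}{X},\qquad\text{and}\qquad\|\chi_{J,K}\|_1\le\frac{CK^2\delta(J)}J\quad\text{if }J>K.\tag{6.2}$$
These bounds suffice. The terms with $J\le K$ are at most $CK^{-1}\log^C2K$. Those with $J>K$ are at most
$$C\log^C(2J)\min\big(K^{-1},K\delta(J)\big)\le C\log^C(2J)\,\delta(J)^{1/2}.$$
Both bounds are summable over the corresponding dyadic pairs.

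To prove (6.2), we may assume $X$ is large. Take $k=\lceil(\log X)^{2/\beta}\rceil$ and $Q=Q_k$ from Proposition 4.3(d). Replacing $\chi$ by $\mathbf 1_{\{Q<0\}}$ costs at most $X^{-10}$ in $L^1$. This indicator has $O(k^3)$ jumps on each horizontal or vertical circle, so (6.1) gives the first bound.

Now let $J>K$. By Proposition 4.3(a) and (d), $Q$ does not vanish identically on any vertical circle. Apart from finitely many points, its zero set in $[0,1]^2$ is a union of at most $k^C$ smooth graphs $y=\xi(x)$ over open intervals. We can arrange that on each graph $\xi$ and $\xi'$ are monotone, and that either $|\xi'|\le J^{1/2}$ throughout (a *flat* graph) or $|\xi'|\ge J^{1/2}$ throughout (a *steep* graph).

Indeed, factor $Q$ as a Laurent polynomial in $e(x),e(y)$. On each irreducible factor, each of the conditions $\xi=0$, $\xi'=0$, $\xi'=\pm J^{1/2}$, $\xi''=0$ holds either identically or, by Bézout's theorem, at no more than $k^C$ points. The same bound applies to singular points and vertical tangents. Cut along the vertical lines through all these points.

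The function $c_l(x)=\int\mathbf 1_{\{Q<0\}}(x,y)e(-ly)\,dy$ is continuous, because no vertical circle lies in the zero set. It is therefore absolutely continuous, with
$$c_l'(x)=\sum_{\xi}\epsilon_\xi\,\xi'(x)\,e(-l\xi(x)),\qquad\epsilon_\xi\in\{0,\pm1\},$$
where each summand is extended by zero outside its interval.

A flat summand has variation at most $CJ^{1/2}(1+|l|)$.

The $L^1$ norm of a steep summand is at most the length of the range of $\xi$. Its interval has length at most $J^{-1/2}$; fix a point $x_0$ in it. For every $y$ in the range of $\xi$, the point $(x_0,y)$ is within horizontal distance $J^{-1/2}$ of a zero of $Q$. So at $(x_0,y)$, the energy $E$ is within $e^{-k}+CkJ^{-1/2}\le J^{-1/3}$ of the spectrum of $H_{[0,k)}$ or $H_{[1,k)}$. Proposition 4.3(a), applied on the single fibre $x=x_0$, shows that the range of $\xi$ has length at most $Ck\exp(-(\frac13\log J)^\beta)$.

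By (6.1),
$$\|\mathcal P_Jc_l\|_1\le \frac{Ck^C}{J}\Big((1+|l|)J^{-1/2}+\exp\big(-(\tfrac13\log J)^\beta\big)\Big)\le\frac{C(1+|l|)\,\delta(J)}{J}.$$
Summing over $|l|\le2K$ gives the second bound in (6.2). $\square$

### Proof of Theorem 2

Suppose the theorem fails. Then there are $h_m\to0$ and energies $E_m$ in bounded gaps of the corresponding spectra. We may assume $E_m\to E_\infty$. Let $\chi^{(m)}$ be the function $\chi$ for $(h_m,E_m)$, and let $\rho_m$ be the integrated density of states at $E_m$. Since $\operatorname{supp}d\rho=\Sigma$, we have $0<\rho_m<1$.

By Lemma 2.1 and Proposition 4.3(c), for each $m$ the Birkhoff sums of $F_m=\chi^{(m)}-\rho_m$ are bounded in $L^2$. Let $-g_m$ be a weak limit point of their Cesàro means. Then $g_m$ is real, $\langle g_m\rangle=0$, and
$$g_m\circ T-g_m=\chi^{(m)}-\rho_m .$$
Since $\chi^{(m)}$ is integer-valued, $e(g_m)\circ T=e(-\rho_m)e(g_m)$. As $e(-\rho_m)\ne1$, integration gives
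$$\langle e(g_m)\rangle=0.\tag{6.3}$$

For fixed $k$, the functions $\chi_k$ for $(h_m,E_m)$ converge almost everywhere to $\mathbf 1_{\{f(y)<E_\infty\}}$. By the uniform bound in Proposition 4.3(c), $F_m$ converges in $L^1$ to a function $F_\infty$ of $y$ alone. Lemma 6.2 and dominated convergence give $\|F_m-F_{m'}\|_*\to0$ as $m,m'\to\infty$. By Lemma 6.1, $g_m$ converges in $L^1$ to some $g$, with $\langle g\rangle=0$ and
$$g\circ T-g=F_\infty(y).$$

Compare Fourier coefficients at $(j,l)$ with $j\neq0$. For $l=0$ we get $\hat g(j,0)=0$, because $\alpha$ is irrational. For $l\ne0$ we get $|\hat g(j-l,l)|=|\hat g(j,l)|$. These equalities join any given coefficient to infinitely many others, since at most one link, at $j=0$, is missing from each chain. By the Riemann–Lebesgue lemma, all coefficients vanish.

So $g=0$ and $\langle e(g_m)\rangle\to1$. This contradicts (6.3). $\square$

## 7. Localization

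It remains to prove Theorem 1(2). Use the coordinates $\omega=2\alpha$ and $p=(u,v)=(x+\alpha,y)$. The change of variables preserves Haar measure on $\mathbb T^3$, and the skew-shift becomes $T_\omega(u,v)=(u+\omega,v+u)$.

We use the standard degree and covering bounds for semi-algebraic sets [B05, Ch. 9], and the following lemma.

**Lemma 7.1** (Bourgain [B05, Lemma 15.26]; restated in [SY, Lemma 3.3]). *Let $S\subset\mathbb T^3$ be semi-algebraic of degree at most $d$, with $|S|<\exp(-d^{\varepsilon})$ for a fixed $\varepsilon>0$. Let $\log\log J\ll\log d\ll\log J$. Then for each fixed $p_0\in\mathbb T^2$,*
$$|\{\omega:(\omega,T_\omega^jp_0)\in S\text{ for some }j\in[J,2J]\}|<J^{-c},$$
*where $c>0$ is a constant.*

The lemma also covers negative times, because $T_\omega^{-j}(u,v)=\iota T_\omega^{j+1}(-u,u+v)$ with $\iota(u,v)=(\omega-u,v)$.

Fix $p_0$ and a rational $\gamma>0$. Let $k$ run through large powers of two. Approximate each $f(\theta_n)$ within $e^{-k^2}$ by a polynomial in $(\omega,u,v)\in[0,1]^3$ of degree at most $(k+|n|)^C$. Tildes refer to this approximate potential.

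Let $\Omega_t(\omega,E)$ be the set of $p$ at which at least one of the bounds
$$\|\tilde G_k\|_{\rm HS}\le t^{-1}\exp(k^{1-\sigma}),\qquad|\tilde G_k(k/2,0)|\le e^{-tk},\qquad|\tilde G_k(k/2,k-1)|\le e^{-tk}$$
fails. This is a semi-algebraic condition of degree at most $k^C$ in $(\omega,E,p)$. By the resolvent identity,
$$\Omega_{\gamma/6}(\omega,E)\subset\Omega_{\gamma/5}(\omega,E')\subset\Omega_{\gamma/3}(\omega,E)\qquad\text{if }|E-E'|\le e^{-\gamma k/4}.\tag{7.1}$$
If $E$ satisfies a $(\gamma,n)$-criterion, Proposition 4.3(b) gives, for large $k$,
$$|\Omega_{\gamma/3}(\omega,E)|\le\exp(-k^\sigma).\tag{7.2}$$

**Elimination of the energy.** Fix a large constant $C_1$. Let $\mathcal S_k$ be the set of $(\omega,p)$ for which there are an interval $I\subset[-k^{C_1},k^{C_1}]$ and an eigenvalue $E'$ of $\tilde H_I(\omega,p_0)$ such that:

- $p\in\Omega_{\gamma/5}(\omega,E')$, and
- $\Omega_{\gamma/5}(\omega,E')$ contains no disc of radius $\exp(-k^\sigma/3)$.

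By quantifier elimination in a bounded number of variables, $\mathcal S_k$ is semi-algebraic of degree at most $k^C$. A semi-algebraic subset of $[0,1]^2$ of degree $d$ that contains no disc of radius $r$ lies within $r$ of its boundary, so it has measure at most $d^Cr$. Hence $|\mathcal S_k|\le k^C\exp(-k^\sigma/3)$.

Take $C_2$ large. By Lemma 7.1 and Borel–Cantelli, for almost every $\omega$ and all large $k$,
$$(\omega,T_\omega^jp_0)\notin\mathcal S_k\qquad\text{for }k^{C_2}\le|j|\le k^{2C_2}.\tag{7.3}$$

**Decay.** Fix such an $\omega$. Let $E$ satisfy a $(\gamma,n)$-criterion, and let $\psi\ne0$ be a polynomially bounded solution of $H\psi=E\psi$ at the phase $p_0$. Whenever $T_\omega^jp_0\notin\Omega_t(\omega,E)$, the Poisson formula gives
$$|\psi(j+k/2)|\le Ce^{-tk}\max\big(|\psi(j-1)|,|\psi(j+k)|\big).\tag{7.4}$$

If $C_1$ is large enough, (7.2) and Lemma 2.2(b) give $j_\pm$ with $k\le\pm j_\pm\le k^{C_1}/2$ and $T^{j_\pm}_\omega p_0\notin\Omega_{\gamma/3}(\omega,E)$. The restriction of $\psi$ to $I=(j_-+k/2,\ j_++k/2)$ has norm bounded below as $k\to\infty$. By (7.4) it is an approximate eigenvector, so $\tilde H_I$ has an eigenvalue $E'$ with $|E-E'|\le e^{-\gamma k/4}$.

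By (7.1) and (7.2), $\Omega_{\gamma/5}(\omega,E')$ contains no disc of radius $\exp(-k^\sigma/3)$. So (7.3) and (7.1) give $T^j_\omega p_0\notin\Omega_{\gamma/6}(\omega,E)$ for $k^{C_2}\le|j|\le k^{2C_2}$. Iterating (7.4) $\lfloor|i|/(2k)\rfloor$ times yields
$$|\psi(i)|\le e^{-\gamma|i|/20}\qquad\text{for }4k^{C_2}\le|i|\le k^{2C_2}/4 .$$
These ranges cover all large $|i|$.

Take the union of the exceptional sets over rational $\gamma$ and apply Fubini's theorem. For almost every $(\alpha,z)$, every polynomially bounded solution with energy in $\mathcal G$ decays exponentially. By Schnol's theorem, the spectrum in $\mathcal G$ is pure point. This completes the proof of Theorem 1. $\square$

## References

- [ABD] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).
- [AFU] A. Avila, G. Forni, C. Ulcigrai, *Mixing for time-changes of Heisenberg nilflows*, J. Differential Geom. 89 (2011).
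- [B00] J. Bourgain, *Positive Lyapounov exponents for most energies*, Lecture Notes in Math. 1745 (2000).
- [B02] J. Bourgain, *On the spectrum of lattice Schrödinger operators with deterministic potential*, J. Anal. Math. 87 (2002).
- [B05] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Studies 158, 2005.
- [BG] J. Bourgain, M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000).
- [BGS] J. Bourgain, M. Goldstein, W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z$ with potentials given by the skew-shift*, Comm. Math. Phys. 220 (2001).
- [CGS] J. Chan, M. Goldstein, W. Schlag, *On non-perturbative Anderson localization for $C^\alpha$ potentials generated by shifts and skew-shifts*, arXiv:math/0607302.
- [DF] D. Damanik, J. Fillman, *One-Dimensional Ergodic Schrödinger Operators I*, AMS, 2022.
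- [F] A. Furman, *On the multiplicative ergodic theorem for uniquely ergodic systems*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).
- [GSV] M. Goldstein, W. Schlag, M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. 217 (2019).
- [H] M. Herman, *Une méthode pour minorer les exposants de Lyapounov…*, Comment. Math. Helv. 58 (1983).
- [HLS] R. Han, M. Lemm, W. Schlag, *Effective multi-scale approach to the Schrödinger cocycle over a skew shift base*, arXiv:1803.02034.
- [J] R. Johnson, *Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients*, J. Differential Equations 61 (1986).
- [Ka] A. Katok, *Combinatorial Constructions in Ergodic Theory and Dynamics*, AMS, 2003.
- [K1] H. Krüger, *On the spectrum of skew-shift Schrödinger operators*, arXiv:1009.0913.
- [K2] H. Krüger, *Multiscale analysis for ergodic Schrödinger operators and positivity of Lyapunov exponents*, arXiv:0905.1791.
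- [K3] H. Krüger, *An explicit skew-shift Schrödinger operator with positive Lyapunov exponent at small coupling*, arXiv:1206.1362.
- [Le] B. Ya. Levin, *Lectures on Entire Functions*, AMS, 1996.
- [SW] Y. Shi, L. Wen, *All coupling Anderson localization in the quantum kicked rotor model*, arXiv:2611.18320.
- [SY] J. Shi, X. Yuan, *Anderson localization for the quantum kicked rotor model*, arXiv:1909.13763.
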